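\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\parskip=\medskipamount

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\euc}{g_{\mathrm{euc}}}
\newcommand{\rd}{g_{\mathrm{round}}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{propA}[thm]{Proposition}
\newtheorem*{reA}{Theorem A}
\newtheorem*{reB}{Theorem B}
\newtheorem*{reC}{Theorem C}
\newtheorem*{reD}{Proposition D}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{question}{Question}

\title[Quasiconformal Stability]{On Quasiconformal Stability for Scalar Curvature and the Yamabe Constant}
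\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a complete metric of bounded curvature in dimension $n\ge 3$, with scalar curvature bounded below and nearly Euclidean entropy. Lee-Naber-Neumayer proved that $g$ is locally close to Euclidean in $L^p$ for finite $p$, and showed that this fails for $p=\infty$. We prove that the failure is caused only by the conformal factor: some conformal multiple of $g$ is $C^0$ close to a metric of uniformly bounded geometry. If the scalar curvature is non-negative and the entropy is nearly Euclidean at every scale, the comparison space can be taken to be $\R^n$. The same method proves $C^0$ stability for the Yamabe constant of $S^n$ among simply connected conformal infinities of Poincar\'e-Einstein manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Every Riemannian surface has isothermal coordinates, and every metric on $S^2$ is conformal to a round one. So however badly a two dimensional metric degenerates locally, the degeneration is carried by a single function. In dimension $n\ge 3$, conformal flatness is instead a rigid condition, which often appears as the equality case of a sharp inequality. This paper concerns two such inequalities.

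The first involves the Yamabe constant of a closed manifold,
\[
Y(M,[g])=\inf_{u>0}\frac{\int_M \frac{4(n-1)}{n-2}|\nabla u|^2+Ru^2\,dv}{\left(\int_M u^{2n/(n-2)}\,dv\right)^{(n-2)/n}}.
\]
The work of Aubin \cite{Aubin} and Schoen \cite{Schoen} on the Yamabe problem shows that $Y(M,[g])\le Y(S^n,[\rd])$, with equality only for the round class; see \cite{LP}. Mazurowski and Yao \cite{MY} raised the corresponding stability problem for $n=3$.

\begin{question}\label{q1}
In what sense is a conformal class on $S^n$ with nearly maximal Yamabe constant close to the round class?
\end{question}

The second inequality involves Perelman's entropy \cite{Per},
\[
\mu(g,\tau)=\inf\left\{\int_M \big[\tau(|\nabla f|^2+R)+f-n\big]\frac{e^{-f}\,dv}{(4\pi\tau)^{n/2}}:\ \int_M \frac{e^{-f}\,dv}{(4\pi\tau)^{n/2}}=1\right\}.
\]
We write $\nu(g,\tau)=\inf_{0<s<\tau}\mu(g,s)$. A complete manifold of bounded curvature satisfies $\mu(g,\tau)\le 0$, with equality only for Euclidean space.

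\begin{question}\label{q2}
In what sense is a manifold with a scalar curvature lower bound and nearly zero entropy close to Euclidean space?
\end{question}

The two questions are related. Blowing up a Yamabe positive class on $S^3$ by a Green's function produces a scalar flat, asymptotically flat manifold. It is shown in \cite{MY} that if the Yamabe constant is nearly maximal, then this blow up model has nearly Euclidean isoperimetric constant, and hence nearly zero entropy.

\subsection{Earlier Stability Results}
Distances behave poorly under a scalar curvature lower bound, and so stability theorems in this subject usually have weak conclusions. We mention three lines of work.

\begin{itemize}
\item[(i)] {\bf Removing a bad set}: Dong-Song \cite{DS} proved that the three dimensional positive mass theorem is stable after one discards a region with small boundary area. Wang-Zhang \cite{WZ} treat all dimensions.

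\item[(ii)] {\bf Weakening the norm}: Lee-Naber-Neumayer \cite{LNN} answered Question \ref{q2} by constructing charts in which the metric is $L^p$ close to Euclidean, for any given $p<\infty$. This gives closeness in their $d_p$ distance, which is the form of stability obtained in \cite{MY}. Their examples, and the drawstrings of Kazaras-Xu \cite{KX}, show that even Gromov-Hausdorff closeness can fail. Distances can be controlled under an additional volume upper bound \cite{Neu}.

\item[(iii)] {\bf Passing to a filling}: Li-Qing-Shi \cite{LQS} proved that a Poincar\'e-Einstein manifold has sectional curvature close to $-1$ if its conformal infinity has nearly maximal Yamabe constant. This controls the change of the conformal structure from one scale to the next, but not the total change over all scales.
\end{itemize}

We show that no set has to be removed and no norm has to be weakened, provided one allows a conformal change.

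\subsection{Main Results}
All manifolds are connected and all metrics are smooth. We always assume $n\ge3$.

\begin{defn}
The {\it dilatation} between two metrics $g$ and $h$ on $M$ is
\[
K(g,h)=\sup\left\{\frac{|v|_g}{|w|_g}:\ x\in M,\ v,w\in T_xM,\ |v|_h=|w|_h=1\right\}.
\]
\end{defn}

The function $\log K$ is a distance between conformal classes. If $K(g,h)\le1+\eps$, then the conformal multiple $\hat g$ of $g$ with the same volume form as $h$ satisfies
\[
(1+\eps)^{-2}h\le \hat g\le(1+\eps)^2h
\]
at every point. Our first result is an $L^\infty$ form of the $\eps$-regularity theorem of \cite{LNN}.

\begin{thm}\label{A}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $(M^n,g)$ is complete with bounded curvature, and that
\[
R\ge-1,\qquad \nu(g,2)\ge-\delta.
\]
Let $\bar g$ be the Ricci flow of $g$ at time one. Then there is a diffeomorphism $F$ of $M$ such that
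\[
K(g,F^*\bar g)\le1+\eps\qquad\text{and}\qquad \sup_{x\in M} d_{\bar g}(x,F(x))\le\eps.
\]
\end{thm}

The constant $\delta$ does not depend on the curvature bound for $g$. By \cite{LNN}, the metric $\bar g$ exists, has small curvature, and has injectivity radius at least $c(n)$. Thus $g$ has almost isothermal coordinates on every $\bar g$-ball of a definite radius. The examples in \cite{LNN} show that the conformal factor cannot be dispensed with. Theorem \ref{A} says that, up to a bi-Lipschitz error close to one, all such examples come from conformal factors. When the hypotheses hold at every scale, the conclusion is global.

\begin{thm}\label{B}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $(M^n,g)$ is complete with bounded curvature and $R\ge0$. Assume either that $\mu(g,\tau)\ge-\delta$ for all $\tau>0$, or that the isoperimetric constant of $M$ is at least $1-\delta$ times that of $\R^n$. Then there is a diffeomorphism $F\colon M\to\R^n$ with $K(g,F^*\euc)\le1+\eps$.
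\end{thm}

We now return to Question \ref{q1}. A {\it Poincar\'e-Einstein filling} of $(M^n,[g])$ is a metric $g_+$ on the interior $X$ of a compact manifold $\overline X$ with boundary $M$, such that $\Ric(g_+)=-ng_+$ and $\rho^2g_+$ extends to a $C^{3,\alpha}$ metric on $\overline X$ inducing $[g]$. Here $\rho$ is a defining function for the boundary.

\begin{thm}\label{C}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $(M^n,[g])$ is closed and simply connected, has a Poincar\'e-Einstein filling, and satisfies
\[
Y(M,[g])\ge(1-\delta)\,Y(S^n,[\rd]).
\]
Then there is a diffeomorphism $F\colon M\to S^n$ with $K(g,F^*\rd)\le1+\eps$.
\end{thm}

In dimension three, Theorem \ref{B} and \cite{MY} give an answer to Question \ref{q1} that makes no reference to fillings (Corollary \ref{three}). Theorem \ref{A} also gives a stability theorem for flat tori (Corollary \ref{torus}).

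\begin{rem}
Some topological assumption is needed in Theorem \ref{C}. Product classes on $S^1\times S^{n-1}$ have hyperbolic fillings, and their Yamabe constants approach that of the sphere as the circle becomes long \cite{Kob}.
\end{rem}

\begin{rem}
For $n\ge4$ we do not remove the assumption that a filling exists, so our answer to Question \ref{q1} in these dimensions is a partial one. For existence results, see \cite{GL} near the round class and \cite{MWYZ} for $n=3$. We also do not estimate $\delta$ in terms of $\eps$.
\end{rem}

\subsection{Sketch of Proof}
In each theorem there is a natural way to view $g$ at scale $2^{-j}$, given by the Ricci flow or by the geodesic spheres of the filling. After magnifying this scale to unit size, we get a sequence of metrics $h_j$. We write $d_j$, $B_j(x,r)$ and $dv_j$ for the distance, balls and volume form of $h_j$, and $\B_r$ for the Euclidean ball of radius $r$ about the origin.

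\begin{defn}\label{adm}
Let $h_0,h_1,\dots$ be complete metrics on $M^n$ and set $E_j=\frac14h_{j+1}-h_j$. Norms and derivatives of $E_j$ are taken with respect to $h_j$. The sequence is {\it $(\sigma,P)$-admissible} if
\begin{itemize}
\item[(i)] every point is the center of a chart onto $\B_{10}$ in which $h_0(0)=I$ and $|\partial h_0|\le\sigma$;
\item[(ii)] $|E_j|+|\nabla E_j|+|\nabla^2E_j|\le\sigma$ for all $j$;
\item[(iii)] $\int_{B_j(x,1)}|E_i|^2\,dv_i\le P\,2^{(n-1)(i-j)}$ for all $x\in M$ and all $i\ge j$.
\end{itemize}
\end{defn}

Condition (iii) says that the errors concentrate near sets of codimension at least one. It is here that the sign of the scalar curvature or of the Yamabe constant enters. The errors need not be summable at any given point, and $K(h_0,h_j)$ may tend to infinity. We show that they can nevertheless be absorbed by a diffeomorphism.

\begin{propA}\label{D}
Given $n$, $P$ and $\eps>0$, there are an integer $m\ge1$ and a number $\sigma>0$ with the following property. If $(h_j)$ is $(\sigma,P)$-admissible and $j$ is a multiple of $m$, then there is a diffeomorphism $F_j$ of $M$ such that $G_j=F_j^*h_0$ satisfies
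\[
K(G_j,h_j)\le1+\eps,\quad d_0(x,F_j(x))\le\eps,\quad |\nabla^{G_j}-\nabla^{h_j}|_{h_j}\le1,\quad G_j\le2^{-j}h_j.
\]
\end{propA}

We measure distortion by a function $\Phi$ of the metric. Before an error arrives, we lower $\Phi$ on the thin set where it will occur, at the price of a much smaller increase nearby. Under the diffeomorphism $\mathrm{id}+V$, the first variation of $\Phi$ is $\langle T,DV\rangle$ for a trace free symmetric matrix $T$. If $T$ is invertible, then $V$ is found by solving a divergence equation.

If $T$ is singular, this can fail. For $T=\operatorname{diag}(1,-1,0,\dots,0)$, the first variation integrates to zero over every plane parallel to the first two axes. We therefore choose $\Phi$ so that it is strictly concave in some rank one direction wherever $T$ is singular. A corrugation then lowers $\Phi$ at second order.

Several of these ideas have a history. The scale by scale correction is in the spirit of Uchiyama's proof of the Fefferman-Stein decomposition \cite{Uch}, and the corrugations are those of Nash and Kuiper \cite{Nash,Kui}. The choice of $\Phi$ is suggested by Iwaniec's discovery that the linear dilatation is not rank one convex for $n\ge3$; see \cite{Iwa,HM}. The closest recent parametrization theorems are the bi-Lipschitz charts under Ricci lower bounds \cite{OAI} and the quasisymmetric parametrization of chord-arc hypersurfaces \cite{CA}; see also \cite{Heat}. The spaces in \cite{OAI,CA} are Gromov-Hausdorff close to Euclidean space at all small scales, whereas ours need not be.

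\subsection{Organization}
Section \ref{sec:local} contains the local correction. In Section \ref{sec:scales}, we iterate it and prove Proposition \ref{D}. Theorems \ref{A} and \ref{B} and their corollaries are proved in Section \ref{sec:flow}, and Theorem \ref{C} is proved in Section \ref{sec:pe}.

\section{A local correction}\label{sec:local}

For a positive definite symmetric matrix $A$, define
\[
\Phi(A)=\min_{c>0}\ \tr\,(cA-I)^4.
\]
This function is locally Lipschitz and depends only on the ratios of the eigenvalues. If $A$ is not a multiple of $I$, the expression being minimized has positive second derivative in $c$. Hence $\Phi$ is smooth on $\{\Phi>0\}$. On this set, we define a matrix $T_A$ and a quadratic form $Q_A$ by
\[
\Phi\big((I+L)^\top A(I+L)\big)=\Phi(A)+\langle T_A,L\rangle+Q_A(L)+O(|L|^3).
\]
Both are unchanged when $A$ is scaled. If $A$ is scaled so that the minimum occurs at $c=1$, and $H=A-I$, then
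\begin{equation}\label{T}
T_A=8AH^3,\qquad \tr T_A=0.
\end{equation}
In particular, $T_A$ is symmetric. We write $p\otimes\xi=p\,\xi^\top$.

\begin{lem}\label{alg}
Assume that $\Phi(A)>0$ and that $T_A$ is singular. Then there are $p,\xi\in\R^n$ such that
\[
T_A\xi\ne0,\qquad p\cdot T_A\xi=0,\qquad Q_A(p\otimes\xi)<0.
\]
\end{lem}

\begin{proof}
Scale $A$ so that \eqref{T} holds. Then $H$ has a unit null vector $e$. Since $H\ne0$ and $\tr AH^3=0$, it also has eigenvalues of both signs. All its eigenvalues exceed $-1$. Thus, in the span of an eigenvector with positive eigenvalue and one with negative eigenvalue, there is $v\ne0$ with
\begin{equation}\label{v}
v\cdot H^3v+\tfrac12|H^2v|^2=0.
\end{equation}
For small $s>0$, set
\[
\xi=e+sv,\qquad \zeta=e-s\left(v+\tfrac12Hv\right),\qquad p=A^{-1}\zeta.
\]
Then $T_A\xi=8sAH^3v\ne0$, and $p\cdot T_A\xi=8\,\zeta\cdot H^3\xi=0$ by \eqref{v}.

Put $E=\zeta\otimes\xi+\xi\otimes\zeta$. We have
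\[
A_t:=(I+t\,p\otimes\xi)^\top A(I+t\,p\otimes\xi)=A+tE+t^2(p\cdot Ap)\,\xi\otimes\xi.
\]
Now $\Phi(A_t)\le\tr(A_t-I)^4$, with equality at $t=0$. Comparing second order terms gives
\[
Q_A(p\otimes\xi)\le4(p\cdot Ap)\,\xi\cdot H^3\xi+4|HE|^2+2\tr(HEHE).
\]
Here $p\cdot Ap=1+O(s^2)$ and $\xi\cdot H^3\xi=-\frac12s^2|H^2v|^2$. Moreover, $HE=-\frac s2(H^2v)\otimes e+O(s^2)$ and $e\cdot H^2v=0$. Therefore
\[
Q_A(p\otimes\xi)\le-2s^2|H^2v|^2+s^2|H^2v|^2+O(s^3),
\]
which is negative for small $s$.
\end{proof}

In the next lemma, $\Gamma(G)$ denotes the Christoffel symbols of $G$. It will be important that $\Lambda'$ does not depend on $\rho$.

\begin{lem}\label{move}
Fix $\eps,\eta\in(0,\frac14]$ and $\Lambda\ge1$. There are $\theta=\theta(n,\eta)>0$ and $\Lambda'=\Lambda'(n,\eps,\eta,\Lambda)$ such that the following holds for every $\rho\in(0,1)$ and all $0<\lambda\le\lambda_0(n,\eps,\eta,\Lambda,\rho)$. Let $G$ be a metric on $\B_5$ and let $Z\subset\B_2$. Assume that
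\[
\tfrac14\eps^4\le\Phi(G(0))\le\eps^4,\qquad|\Gamma(G)|\le\Lambda\lambda,\qquad|Z+\B_\rho|\le\theta.
\]
Then there is a diffeomorphism $\phi$ of $\B_5$, equal to the identity outside $\B_4$, such that
\[
\|\phi-\mathrm{id}\|_{C^1}\le\Lambda'\lambda,\qquad|\Gamma(\phi^*G)|\le\Lambda'\lambda,\qquad\Phi(\phi^*G)\le\Phi(G)+\lambda^2(\eta-\mathbf 1_Z).
\]
\end{lem}

\begin{proof}
In this proof, $C$ denotes a constant depending on $n$ and $\eps$. Scale $G$ so that $A=G(0)$ has determinant one. Then $A$ lies in the compact set
\[
\mathcal K=\{\det A=1,\ \tfrac14\eps^4\le\Phi(A)\le\eps^4\},
\]
and $|G-A|+|\partial G|\le C\Lambda\lambda$ on $\B_5$. Write $T=T_A$ and $Q=Q_A$.

The conclusion of Lemma \ref{alg} persists for nearby matrices $A'$, after projecting $p$ onto $(T_{A'}\xi)^\perp$. By the compactness of $\mathcal K$, one of the following therefore holds:
\begin{itemize}
\item[(a)] $T$ is invertible and $|T^{-1}|\le C$;
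\item[(b)] there are $p,q,\xi$ of length at most $C$ with $p\cdot T\xi=0$, $q\cdot T\xi=1$ and $Q(p\otimes\xi)=-2$.
\end{itemize}
In both cases we take $\phi=\mathrm{id}+V$, where $V\in C^\infty_c(\B_4)$ and $\|V\|_{C^1}\le C\lambda$. This is a diffeomorphism for small $\lambda$. Since $\phi^*G=(I+DV)^\top (G\circ\phi)(I+DV)$, Taylor's formula gives
\begin{equation}\label{taylor}
\Phi(\phi^*G)\le\Phi(G)+\langle T_{G},DV\rangle+Q(DV)+C\Lambda\lambda|V|+O(\lambda^3).
\end{equation}
The constant in $O(\lambda^3)$ is allowed to depend on all the parameters other than $\lambda$. We also have
\begin{equation}\label{gamma}
|\Gamma(\phi^*G)|\le C(\Lambda\lambda+|D^2V|).
\end{equation}

{\it Case} (a). By mollification, choose a smooth $\chi$ with $\mathbf 1_Z\le\chi\le\mathbf 1_{Z+\B_\rho}$ whose derivatives are bounded in terms of $\rho$. Fix a non-negative $\chi_0\in C_c^\infty(\B_3)$ with integral one, and choose $\theta$ so that $\theta\sup\chi_0\le\eta/2$. Then $f=\chi-(\int\chi)\chi_0$ has integral zero and $f\ge\mathbf 1_Z-\eta/2$. By Bogovskii's formula \cite{Bog}, there is $V_0\in C_c^\infty(\B_4)$ with $\operatorname{div}V_0=-f$ and $\|V_0\|_{C^2}\le C(n,\rho)$.

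Take $V=\lambda^2T^{-1}V_0$. Then $\langle T,DV\rangle=-\lambda^2f$, and $\|V\|_{C^2}\le\lambda$ for small $\lambda$. By \eqref{taylor},
\[
\Phi(\phi^*G)\le\Phi(G)-\lambda^2f+O(\lambda^3).
\]
Together with \eqref{gamma}, this proves the lemma in this case.

{\it Case} (b). Fix $\chi\in C_c^\infty(\B_4)$ with $\chi=1$ on $\B_2$. Let $N\ge1$ and set $\tau=N\xi\cdot x$. Define
\[
\psi=-N^{-2}\chi\cos\tau,\qquad V_1=(Tq\cdot\nabla\psi)\,p-(Tp\cdot\nabla\psi)\,q.
\]
The symmetry of $T$ and $D^2\psi$ gives the exact identity $\langle T,DV_1\rangle=0$. Moreover,
\[
|V_1|+|DV_1-\chi\cos\tau\;p\otimes\xi|\le C/N,\qquad |D^2V_1|\le CN.
\]
The function $f=\lambda^{-1}\langle T_G-T,p\otimes\xi\rangle$ satisfies $|f|+|\partial f|\le C\Lambda$. Let $\tilde f$ be its mollification at scale $1/N$, and define
\[
V_2=\left(\frac{\chi^2\sin2\tau}{2N}-\frac{\chi\tilde f\sin\tau}{N}\right)q,\qquad V=\lambda V_1+\lambda^2V_2.
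\]
The $C^2$ norm of $V_2$ is bounded in terms of $n$, $\eps$, $\Lambda$ and $N$. Up to errors bounded by $C\Lambda\lambda^2/N+O(\lambda^3)$, we have $\Lambda\lambda|V|\approx 0$ and
\begin{align*}
\langle T_G,\lambda DV_1\rangle&\approx\lambda^2\chi f\cos\tau,\\
\langle T_G,\lambda^2DV_2\rangle&\approx\lambda^2(\chi^2\cos2\tau-\chi f\cos\tau),\\
Q(DV)&\approx-2\lambda^2\chi^2\cos^2\tau.
\end{align*}
The right hand sides add up to $-\lambda^2\chi^2\le-\lambda^2\mathbf 1_Z$. Choose $N$ so that $C\Lambda/N\le\eta/2$, and then take $\lambda$ small. The estimate for $\Phi$ follows from \eqref{taylor}, and \eqref{gamma} allows us to take $\Lambda'=C(\Lambda+N)$.
\end{proof}

\section{Control across scales}\label{sec:scales}

This section is devoted to Proposition \ref{D}. Throughout, $(h_j)$ is $(\sigma,P)$-admissible with $\sigma$ small, and $C$ depends only on $n$ and $P$. Set
\[
e_j(x)=\sup_{B_j(x,11)}\big(|E_j|+|\nabla E_j|\big).
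\]
The first lemma uses only (i) and (ii) of Definition \ref{adm}.

\begin{lem}\label{charts}
For every $x$ and $j$, there is a chart onto $\B_{10}$ centered at $x$ in which $h_j(0)=I$ and $|\partial h_j|\le\omega_j(x)$, where
\[
\omega_0=\sigma,\qquad\omega_{j+1}=\tfrac34\omega_j+C(n)e_j.
\]
In particular, $\omega_j\le C(n)\sigma$.
\end{lem}

\begin{proof}
Suppose that the chart for $h_j$ has been constructed. Its domain lies in $B_j(x,11)$, and in it $|\partial(h_j+E_j)|\le\omega_j(x)+C(n)e_j(x)$. Pull back $h_{j+1}=4(h_j+E_j)$ by the linear map $L=\frac12(I+E_j(0))^{-1/2}$. The result equals $I$ at the origin, and its derivative is at most $4\|L\|^3(\omega_j(x)+C(n)e_j(x))$. Since $4\|L\|^3\le\frac34$, the lemma follows.
\end{proof}

It follows that each $h_j$-ball of radius $r$ is covered by $C(n,r)$ balls of radius $\frac13$. Next we construct a function which records both the past and the future errors near a point.

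\begin{lem}\label{barrier}
Let $\beta=1/(2n+6)$. There are measurable functions $a_j\colon M\to(0,C\sigma]$ such that
\begin{itemize}
\item[(i)] $\frac12a_j\le a_{j+1}\le2^{n+1}a_j$;
\item[(ii)] $a_j(y)\le Ca_j(x)$ whenever $d_j(x,y)\le12$;
\item[(iii)] $e_j+\omega_j\le Ca_j^\beta$;
\item[(iv)] $\int_{B_j(x,2)}a_{j+m}\,dv_j\le C2^{-m/4}a_j(x)$, provided $m\sigma$ is sufficiently small.
\end{itemize}
\end{lem}

\begin{proof}
For $l\ge0$, define
\[
u_l(x)=\sum_{i\ge l}2^{-(n-\frac12)(i-l)}\int_{B_l(x,1)}|E_i|^3\,dv_i.
\]
Define $\tilde u_l(x)$ in the same way with $B_l(x,13)$ in place of $B_l(x,1)$. By admissibility, $u_l\le\tilde u_l\le C\sigma$. Put $u_l=\sigma$ for $-4\le l\le-1$. Since $B_l(x,13)\subset B_{l-4}(x,1)$ when $l\ge4$, we have
\begin{equation}\label{tilde}
\tilde u_l\le Cu_{l-4}\qquad\text{for all }l\ge0.
\end{equation}
Now set
\[
a_j=\sum_{l=-4}^j2^{-(j-l)/4}u_l.
\]
Property (i) holds because $a_{j+1}=2^{-1/4}a_j+u_{j+1}$ and $u_{j+1}\le2^nu_j$. If $d_j(x,y)\le12$ and $0\le l\le j$, then $u_l(y)\le\tilde u_l(x)$. Thus (ii) follows from \eqref{tilde}.

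For (iii), let $y\in B_j(x,11)$ and $t=|E_j|(y)+|\nabla E_j|(y)$. Since $|\nabla^2E_j|\le1$, Taylor's formula along a geodesic gives a point of $B_j(y,1)$ where $|E_j|\ge ct^2$. Since $|\nabla E_j|\le1$, we have $|E_j|\ge ct^2/2$ on a ball of radius $ct^2/2$ about that point. Hence
\[
t^{2n+6}\le C\tilde u_j(x)\le Ca_j(x).
\]
This bounds $e_j$. The bound for $\omega_j$ follows by induction, using $a_j\le2a_{j+1}$ and $\frac34\cdot2^\beta<1$.

For (iv), let $j<l\le j+m$. If $m\sigma$ is small, then $dv_j\le2\cdot2^{-n(l-j)}dv_l$. Unit balls of $h_l$ have bounded $h_l$-volume, so Fubini's theorem gives
\[
\int_{B_j(x,2)}u_l\,dv_j\le C2^{-n(l-j)}\sum_{i\ge l}2^{-(n-\frac12)(i-l)}\int_{B_j(x,3)}|E_i|^3\,dv_i\le C2^{-(l-j)/2}a_j(x).
\]
Insert this and (ii) into the identity $a_{j+m}=2^{-m/4}\big(a_j+\sum_{l=j+1}^{j+m}2^{(l-j)/4}u_l\big)$.
\end{proof}

For metrics $G$ and $h$, let $\Phi(G;h)$ be the function obtained by evaluating $\Phi$ on the matrix of $G$ in an $h$-orthonormal frame. If $\Phi(G;h)\le\eps^4$ and $\eps\le\frac14$, then $K(G,h)\le1+2\eps$.

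\begin{reD}
Given $n$, $P$ and $\eps>0$, there are an integer $m\ge1$ and a number $\sigma>0$ with the following property. If $(h_j)$ is $(\sigma,P)$-admissible and $j$ is a multiple of $m$, then there is a diffeomorphism $F_j$ of $M$ such that $G_j=F_j^*h_0$ satisfies
\[
K(G_j,h_j)\le1+\eps,\quad d_0(x,F_j(x))\le\eps,\quad |\nabla^{G_j}-\nabla^{h_j}|_{h_j}\le1,\quad G_j\le2^{-j}h_j.
\]
\end{reD}

\begin{proof}
We may assume $\eps\le\frac14$, and it is enough to get $K\le1+2\eps$. We will choose $m$ large in terms of $n$, $P$ and $\eps$, and then choose $\sigma$ small in terms of these and $m$. Set
\[
b_j=a_j^{8/m},\qquad D=2^{8(n+1)}.
\]
For fixed $m$, the functions $b_j$ tend to zero uniformly as $\sigma\to0$. For large $m$, Lemma \ref{barrier} gives
\begin{equation}\label{b}
2^{-8}b_j\le b_{j+m}\le Db_j,\qquad b_j(y)\le2b_j(x)\ \text{ if }d_j(x,y)\le12.
\end{equation}
We also require $m\ge24/\beta$, so that $a_j^\beta\le b_j^3$. By (i)--(iii) of Lemma \ref{barrier}, the tensors $E_j,\dots,E_{j+m-1}$ are then of size $C(m)b_j(x)^3$ in $C^1$ on $B_j(x,11)$. So for small $\sigma$, in the chart for $h_j$ centered at $x$, we have
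\begin{equation}\label{flat}
\|h_j-I\|_{C^1(\B_{10})}+\|4^{-m}h_{j+m}-I\|_{C^1(\B_{10})}\le b_j(x)^2.
\end{equation}

We construct $F_j$ for $j=0,m,2m,\dots$ so that, pointwise on $M$,
\begin{equation}\label{ind}
\Phi(G_j;h_j)\le\eps^4-b_j,\qquad|\nabla^{G_j}-\nabla^{h_j}|_{h_j}\le\sqrt{b_j}.
\end{equation}
Take $F_0=\mathrm{id}$. Assume that \eqref{ind} holds for $j$, and write $b=b_j$ and $b'=b_{j+m}$.

{\it Step 1. The sets to be corrected.} Choose a maximal $1$-separated set $\{x_\alpha\}$ in $(M,h_j)$. Split it into $J=J(n)$ classes so that distinct points of one class are at distance at least $12$. Near $x_\alpha$ we use the chart for $h_j$ from Lemma \ref{charts}. Within one class, the coordinate balls $\B_5$ are disjoint. Define
\[
\eta=\frac1{16DJ},\qquad\rho=2^{-m},\qquad\lambda_\alpha^2=2Db(x_\alpha),\qquad Z_\alpha=\{y\in B_j(x_\alpha,1):b'(y)>\tfrac12b(y)\}.
\]
On $Z_\alpha$ we have $a_{j+m}>2^{-m/8}a_j$. Every point of $Z_\alpha+\B_\rho$ lies in $B_j(x_\alpha,2)$ and is within $d_{j+m}$-distance $2$ of $Z_\alpha$. By Lemma \ref{barrier}(ii), it follows that $a_{j+m}\ge c\,2^{-m/8}a_j(x_\alpha)$ on $Z_\alpha+\B_\rho$. Hence Lemma \ref{barrier}(iv) gives
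\[
|Z_\alpha+\B_\rho|\le C2^{-m/8}\le\theta(n,\eta)
\]
when $m$ is large.

{\it Step 2. The corrections.} Start with $G=G_j$ and go through the classes in order. When the class of $x_\alpha$ is reached, call $\alpha$ {\it active} if the current metric satisfies $\Phi(G;h_j)(x_\alpha)\ge\eps^4/4$. For each active $\alpha$ in the class, apply Lemma \ref{move} with $Z_\alpha$ and $\lambda_\alpha$, and replace $G$ by its pullback.

We check that the lemma applies. By \eqref{b} and \eqref{flat}, one class increases $\Phi(G;h_j)$ by at most
\[
4D\eta\,b+Cb^2=\frac b{4J}+Cb^2.
\]
Thus $\Phi(G;h_j)\le\eps^4$ throughout. Next, suppose that $|\nabla^G-\nabla^{h_j}|_{h_j}\le L_i\sqrt b$ after $i$ classes, where $L_0=1$. Then $|\Gamma(G)|\le C(n)L_i\lambda_\alpha$ in the chart at $x_\alpha$. So Lemma \ref{move} applies with $\Lambda=C(n)L_i$ once $\sigma$ is small. It gives the same kind of bound after $i+1$ classes, with a constant $L_{i+1}$ depending only on $n$, $\eps$ and $L_i$. In particular, $L_J$ does not depend on $m$.

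Let $\phi$ be the composition of all these diffeomorphisms. Set $F_{j+m}=F_j\circ\phi$, so that $G_{j+m}=\phi^*G_j$ is the final value of $G$.

{\it Step 3. Closing the induction.} Using \eqref{flat} to pass from $h_j$ to $h_{j+m}$, we obtain for small $\sigma$ that
\begin{equation}\label{after}
\Phi(G_{j+m};h_{j+m})\le\eps^4-\frac b2-\sum_{\alpha\text{ active}}\lambda_\alpha^2\mathbf 1_{Z_\alpha}.
\end{equation}
We claim that the left hand side is at most $\eps^4-b'$ at each point $y$. If $b'(y)\le b(y)/2$, this follows from \eqref{after}. Otherwise $y\in Z_\alpha$ for some $\alpha$. If $\alpha$ is active, the claim follows from \eqref{after} and $\lambda_\alpha^2\ge Db(y)\ge b'(y)$. If $\alpha$ is not active, then the bound on $\Gamma(G)$ shows that $\Phi(G;h_j)(y)\le\eps^4/2$ when the class of $x_\alpha$ was reached. The later increases total at most $b(y)$, and $b+b'\le\eps^4/2$ for small $\sigma$. This proves the claim.

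A difference of connections scales like inverse length. Hence \eqref{b} and \eqref{flat} give
\[
|\nabla^{G_{j+m}}-\nabla^{h_{j+m}}|_{h_{j+m}}\le2^{1-m}(L_J+1)\sqrt b\le2^{5-m}(L_J+1)\sqrt{b'}.
\]
Since $L_J$ is independent of $m$, this is at most $\sqrt{b'}$ for large $m$. Thus \eqref{ind} holds for $j+m$.

Finally, for small $\sigma$, the bounds in Lemma \ref{move} give $G_{j+m}\le2G_j$ and $d_j(x,\phi(x))\le\eps/2$. The first inequality and \eqref{flat} imply $G_j\le2^{-j}h_j$ by induction. Since $d_0\le(2/3)^jd_j$, summing the second over the stages gives $d_0(x,F_j(x))\le\eps$.
\end{proof}

\section{Quasiconformal closeness to Euclidean space}\label{sec:flow}

In this section, $C$ depends only on $n$. We need the following facts from \cite[Section 3]{LNN}. Given $\kappa\in(0,1)$, there is $\delta=\delta(n,\kappa)>0$ such that every complete metric $g$ with bounded curvature and $\nu(g,2)\ge-\delta$ starts a complete Ricci flow $g(t)$ of bounded curvature on $[0,1]$, with $|\Rm|\le\kappa/t$. Shi's estimates \cite{Shi} then give
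\begin{equation}\label{shi}
|\nabla^k\Rm|\le C_k\,\kappa\,t^{-1-k/2}.
\end{equation}
Perelman's monotonicity and non-collapsing theorems \cite{Per} bound the volumes of unit balls of $g(1)$ from below. By \cite{CGT}, there is $\ell=\ell(n)\ge1$ such that $\ell^2g(1)$ has injectivity radius at least $20$.

\begin{prop}\label{flow}
There is $P=P(n)$ with the following property. Given $\sigma>0$, if $g$ satisfies the hypotheses of Theorem \ref{A} with $\delta$ sufficiently small, then $h_j=\ell^24^jg(4^{-j})$ is $(\sigma,P)$-admissible.
\end{prop}

\begin{proof}
For small $\kappa$, condition (i) holds in normal coordinates. Condition (ii) follows from \eqref{shi} and the formula
\begin{equation}\label{E}
E_j=2\ell^24^j\int_{4^{-j-1}}^{4^{-j}}\Ric(g(t))\,dt.
\end{equation}
The maximum principle gives $R\ge-1$ along the flow. This bound and \eqref{shi} are preserved under parabolic magnification, so it is enough to prove (iii) for $j=0$.

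Using Lemma \ref{charts}, choose for each $y$ a cut-off function $0\le\chi_y\le1$ which equals $1$ on $B_0(y,1)$, is supported in $B_0(y,2)$, and has $C^2$ norm at most $C$ with respect to $g(1)$. Integrating \eqref{shi} in time gives
\[
t^{C\kappa}g(1)\le g(t)\le t^{-C\kappa}g(1),\qquad|\nabla^{g(t)}-\nabla^{g(1)}|_{g(1)}\le Ct^{-\frac12-C\kappa}.
\]
So for small $\kappa$, we have $|\Delta_{g(t)}\chi_y|\le Ct^{-3/4}$ and $|R|\le1/(4t)$.

Let $v=R+1\ge0$ and define
\[
I(t)=\sup_y\int_Mv\chi_y\,dv_{g(t)}.
\]
This is locally bounded on $(0,1]$, and $I(1)\le C$. Since $\partial_tv=\Delta v+2|\Ric|^2$, and the support of $\chi_y$ is covered by $C$ unit balls of $h_0$, we get
\begin{align*}
\frac d{dt}\int v\chi_y\,dv_{g(t)}&=\int\big(2|\Ric|^2\chi_y+v\Delta\chi_y-Rv\chi_y\big)\,dv_{g(t)}\\
&\ge2\int|\Ric|^2\chi_y\,dv_{g(t)}-\Big(Ct^{-3/4}+\frac1{4t}\Big)I(t).
\end{align*}
Integrate from $t$ to $1$, drop the Ricci term, and take the supremum over $y$. Gronwall's inequality then yields $I(t)\le Ct^{-1/4}$. Integrating again, and now keeping the Ricci term, we obtain
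\[
\int_t^1\int_{B_0(y,1)}|\Ric|^2\,dv_{g(s)}\,ds\le Ct^{-1/4}.
\]
For $t=4^{-i}$, formula \eqref{E} gives $|E_i|^2\le Ct\int_{t/4}^t|\Ric|^2\,ds$. Also $dv_i\le Ct^{-n/2}dv_{g(s)}$ for $s\in[t/4,t]$. Therefore
\[
\int_{B_0(y,1)}|E_i|^2\,dv_i\le Ct^{-\frac n2+\frac34}\le C2^{(n-1)i}.\qedhere
\]
\end{proof}

\begin{reA}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $(M^n,g)$ is complete with bounded curvature, $R\ge-1$ and $\nu(g,2)\ge-\delta$. Let $\bar g$ be the Ricci flow of $g$ at time one. Then there is a diffeomorphism $F$ of $M$ such that $K(g,F^*\bar g)\le1+\eps$ and $\sup_x d_{\bar g}(x,F(x))\le\eps$.
\end{reA}

\begin{proof}
By Proposition \ref{flow}, we can apply Proposition \ref{D} with $\eps/2$ to the metrics $h_j$. Here $h_0=\ell^2\bar g$. The flow has bounded curvature up to $t=0$, so $K(g,h_j)\to1$ as $j\to\infty$. Take $F=F_j$ for a large multiple $j$ of $m$.
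\end{proof}

\begin{reB}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $(M^n,g)$ is complete with bounded curvature and $R\ge0$. Assume either that $\mu(g,\tau)\ge-\delta$ for all $\tau>0$, or that the isoperimetric constant of $M$ is at least $1-\delta$ times that of $\R^n$. Then there is a diffeomorphism $F\colon M\to\R^n$ with $K(g,F^*\euc)\le1+\eps$.
\end{reB}

\begin{proof}
Under the isoperimetric assumption, the Euclidean symmetrization $u^*$ of a function $u$ satisfies $\int|\nabla u|^2\ge(1-\delta)^2\int|\nabla u^*|^2$. The Euclidean logarithmic Sobolev inequality at scale $(1-\delta)^2\tau$ then gives $\mu(g,\tau)\ge n\log(1-\delta)$; compare \cite[Section 4]{MY}. So we may assume the entropy bound. It suffices to prove $K\le1+C\eps$ for small $\eps$.

The hypotheses are scale invariant. By uniqueness \cite{CZ}, the flow therefore exists for all time, and $h_j=\ell^24^jg(4^{-j})$ is defined for every integer $j$. For every $k$, the sequence $(h_{j-k})_{j\ge0}$ is $(\sigma,P)$-admissible, where we take $\sigma\le\eps$. Fix $x_0\in M$ and a positive multiple $N$ of $m$ with $K(g,h_N)\le1+\eps$.

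For each positive multiple $k$ of $m$, Proposition \ref{D} gives a metric which is isometric to $h_{-k}$ and is bounded above by $2^{-N-k}h_N$. Multiply it by a constant so that its volume form agrees with that of $h_N$ at $x_0$, and call the result $\hat G_k$. These constants tend to infinity, and
\[
K(\hat G_k,h_N)\le1+\eps,\qquad|\nabla^{\hat G_k}-\nabla^{h_N}|_{h_N}\le1.
\]
In particular, the metrics $\hat G_k$ are uniformly equivalent to $h_N$ on each compact set.

Rescaling the charts for $h_{-k}$, we get diffeomorphisms $f_k\colon\overline\Omega_k\to\overline\B_{r_k}$ with $f_k(x_0)=0$ and $r_k\to\infty$. The metric $f_k^*\euc$ is within a factor $1+C\sigma$ of $\hat G_k$, and $|\nabla^{\hat G_k}df_k|_{\hat G_k}\le1$. Thus each compact set lies in $\Omega_k$ for large $k$, and the maps $f_k$ are locally bounded in $C^2$. Pass to a subsequence so that the $\Omega_k$ increase and $f_k\to F$ in $C^1_{\mathrm{loc}}$. Then $F\colon M\to\R^n$ is a local $C^1$ diffeomorphism with $K(g,F^*\euc)\le1+C\eps$.

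The map $F$ is injective. Indeed, if $F(x)=F(y)$ with $x\ne y$, then for large $k$ the images under $f_k$ of disjoint neighborhoods of $x$ and $y$ would both contain $F(x)$.

To see that $F$ is onto, view $\R^n$ as a subset of $S^n$. The set
\[
\Sigma=S^n\setminus F(M)=\bigcap_k\big(S^n\setminus F(\Omega_k)\big)
\]
is a decreasing intersection of continua, and hence is a continuum. Fix a small closed ball $\overline B$ about $x_0$. Logarithmic cut-offs in $|f_k|$ are compactly supported, equal $1$ on $\overline B$, and have $\int|\nabla u|_g^n\,dv_g\to0$. This integral is conformally invariant, so the conformal capacity between $F(\overline B)$ and $\Sigma$ is zero. By Loewner's theorem \cite{Loe}, the conformal capacity between two disjoint non-degenerate continua is positive. Therefore $\Sigma=\{\infty\}$. Finally, approximate $F$ by a smooth diffeomorphism in the strong $C^1$ topology.
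\end{proof}

\begin{cor}\label{three}
For every $\eps>0$ there is $\delta>0$ such that the following hold.
\begin{itemize}
\item[(i)] Let $g$ be a complete, scalar flat, asymptotically flat metric on $\R^3$ whose $L^2$ Sobolev constant is at least $1-\delta$ times the Euclidean one. Then there is a diffeomorphism $F$ of $\R^3$ with $K(g,F^*\euc)\le1+\eps$.
\item[(ii)] If $Y(S^3,[g])\ge(1-\delta)Y(S^3,[\rd])$, then there is a homeomorphism $F$ of $S^3$ which, away from one point, is a diffeomorphism with $K(g,F^*\rd)\le1+\eps$.
\end{itemize}
\end{cor}

\begin{proof}
It is proved in \cite[Section 3]{MY} that the isoperimetric constant of a metric as in (i) tends to the Euclidean one as $\delta\to0$. So (i) follows from Theorem \ref{B}. For (ii), apply (i) to the Green's function blow up of $g$, and compose with inverse stereographic projection.
\end{proof}

\begin{cor}\label{torus}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Let $g_i$ be metrics on $T^n$ with uniformly bounded volume, $\nu(g_i,2)\ge-\delta$ and $R(g_i)\ge-1/i$. Then for all large $i$ there is a flat metric $g_i'$ with $K(g_i,g_i')\le1+\eps$.
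\end{cor}

\begin{proof}
The metrics $g_i(1)$ have uniformly bounded geometry and volume, and satisfy $R\ge-1/i$. Up to diffeomorphisms, every subsequence therefore has a further subsequence which converges smoothly to a metric on $T^n$ with $R\ge0$. Such a metric is flat \cite{SY,GrL}. Now apply Theorem \ref{A} with $\eps/2$.
\end{proof}

\section{Stability of the Yamabe constant}\label{sec:pe}

Let $(X^{n+1},g_+)$ be a Poincar\'e-Einstein filling of a closed, simply connected manifold $(M,[g])$. Again $C$ depends only on $n$. We use two known results.

First, Li-Qing-Shi \cite{LQS} proved that for every $\kappa>0$ there is $\delta>0$ such that, if $Y(M,[g])\ge(1-\delta)Y(S^n,[\rd])$, then all sectional curvatures of $g_+$ lie within $\kappa$ of $-1$. We assume this from now on. By interior estimates for Einstein metrics, the Weyl tensor satisfies $|\nabla^kW|\le C_k\kappa$.

Second, Lee \cite{Lee} proved that if $Y(M,[g])\ge0$, then there is a function $u>0$ on $X$ with $\Delta u=(n+1)u$ and $|\nabla u|\le u$. The vector field $\nabla\log u$ has length at most one and divergence at least $n$. This gives the Cheeger inequality (compare \cite{HMR})
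\begin{equation}\label{cheeger}
n\int_X\varphi\le\int_X|\nabla\varphi|
\end{equation}
for all compactly supported Lipschitz functions $\varphi\ge0$.

The universal cover of $X$ is diffeomorphic to $\R^{n+1}$, and so it has one end. A collar of $M$ is simply connected, and each of its lifts determines a different end. Hence $X$ is itself simply connected. We fix $o\in X$ and write $g_+=dr^2+\gamma_r$ in global polar coordinates, where $\gamma_r$ is a metric on $S^n$.

\begin{prop}\label{spheres}
There is $P=P(n)$ with the following property. Given $\sigma>0$, choose $r_0\ge2$ sufficiently large and then $\kappa$ sufficiently small, and let $r_j=r_0+j\log2$. Then $h_j=\gamma_{r_j}$ is $(\sigma,P)$-admissible, and $K(h_0,\rd)\le1+\sigma$.
\end{prop}

\begin{proof}
On a ball of fixed radius about $o$, the metric $g_+$ in normal coordinates is within $O(\kappa)$ of the hyperbolic metric in $C^4$. Thus $h_0$ is close to $\sinh^2(r_0)\,\rd$. This gives condition (i) and the last assertion.

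Let $S$ and $H$ be the shape operator and mean curvature of the geodesic spheres. Put $U=S-(\coth r)I$ and $\mathcal W=W(\cdot,\partial_r)\partial_r$. The Riccati equation reads
\begin{equation}\label{riccati}
\nabla_{\partial_r}U+2(\coth r)U+U^2=-\mathcal W.
\end{equation}
Hessian comparison gives $|U|\le C\kappa$. Let $\bar\nabla$ be the connection of $\gamma_r$. For a tangential tensor $\Theta$, we have the commutation formula
\[
(\nabla_{\partial_r}\bar\nabla\Theta)(v)=\bar\nabla_v\nabla_{\partial_r}\Theta-\bar\nabla_{Sv}\Theta+(W*\Theta)(v).
\]
Applying it to \eqref{riccati}, first for $k=1$ and then for $k=2$, we find for $r\ge1$ that
\[
\nabla_{\partial_r}\bar\nabla^kU=-(2+k)(\coth r)\bar\nabla^kU+U*\bar\nabla^kU+O(\kappa).
\]
Since $|\bar\nabla^kU|\le C\kappa$ at $r=1$, a bound of this form holds for all $r\ge1$. Condition (ii) now follows from
\begin{equation}\label{E2}
E_j=2\int_0^{\log2}e^{-2s}\gamma_{r_j+s}\big((S-I)\,\cdot\,,\,\cdot\,\big)\,ds,\qquad S-I=U+(\coth r-1)I.
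\end{equation}

It remains to prove (iii). Let $w=-\tr U=n\coth r-H$. Laplacian comparison gives $w\ge0$, and the trace of \eqref{riccati} is
\[
\partial_rw+2(\coth r)w=|U|^2.
\]
In particular, $\partial_rw\ge-3w$ for $r\ge1$. Hence, along each ray,
\begin{equation}\label{Uw}
\int_r^{r+1}|U|^2\le w(r+1)+3\int_r^{r+1}w\le C\int_r^{r+2}w.
\end{equation}
We estimate $w$ by means of \eqref{cheeger}. If $\varphi$ vanishes near $o$, then $\int H\varphi=-\int\partial_r\varphi$, and so
\begin{equation}\label{test}
\int_X(n-H)\varphi\le\int_X\big(|\nabla\varphi|+\partial_r\varphi\big).
\end{equation}

Fix $x$ and $j$, and write $s=r-r_j$. Choose a Lipschitz function $0\le\chi\le1$ on $S^n$ which equals $1$ on $B_j(x,1)$, vanishes outside $B_j(x,2)$, and has $|d\chi|_{h_j}\le1$. Since $S\ge\frac34I$ and $H\le n\coth r$, for $s\ge0$ we have
\[
|d\chi|^2_{\gamma_r}\le e^{-3s/2},\qquad\operatorname{Vol}_{\gamma_r}B_j(x,2)\le Ce^{ns}.
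\]
Take $\varphi=\chi^2\psi(s)$. Here $\psi=0$ for $s\le-1$, $\psi=1+s$ on $[-1,0]$, $\psi=e^{-(n-1)s}$ on $[0,s_1]$, and $\psi$ decreases linearly to zero on $[s_1,s_1+\tau]$.

The interval $[-1,0]$ contributes at most $C$ to the right hand side of \eqref{test}. On $[s_1,s_1+\tau]$ the integrand is at most $2|d\chi|\psi$, so this contribution vanishes as $\tau\to0$. On $[0,s_1]$, the inequality $\sqrt{y^2+z^2}-y\le z^2/(2y)$ gives
\[
|\nabla\varphi|+\partial_r\varphi\le\frac2{n-1}|d\chi|^2_{\gamma_r}\psi.
\]
This contributes at most $C\int_0^\infty e^{-s/2}\,ds$. Since $0\le w\le n-H+Ce^{-2s}$, letting $s_1\to\infty$ yields
\[
\int_0^\infty e^{-(n-1)s}\int_{B_j(x,1)}w\,dv_{\gamma_{r_j+s}}\,ds\le C.
\]
By \eqref{E2} and \eqref{Uw}, we have $|E_i|^2\le C\int_{r_i}^{r_i+2}w\,dr+Ce^{-4r_i}$. The volume forms of $\gamma_r$ for $r\in[r_i,r_i+2]$ are comparable to $dv_i$. We conclude that
\[
\int_{B_j(x,1)}|E_i|^2\,dv_i\le Ce^{(n-1)(r_i-r_j)}=C2^{(n-1)(i-j)}.\qedhere
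\]
\end{proof}

\begin{reC}
For every $\eps>0$ there is $\delta=\delta(n,\eps)>0$ with the following property. Assume that $(M^n,[g])$ is closed and simply connected, has a Poincar\'e-Einstein filling, and satisfies $Y(M,[g])\ge(1-\delta)Y(S^n,[\rd])$. Then there is a diffeomorphism $F\colon M\to S^n$ with $K(g,F^*\rd)\le1+\eps$.
\end{reC}

\begin{proof}
For small $\delta$, Propositions \ref{spheres} and \ref{D} give diffeomorphisms $F_j$ of $S^n$ with
\[
K(\gamma_{r_j},F_j^*\rd)\le1+\eps/2
\]
for arbitrarily large $j$. It remains to compare large geodesic spheres with the boundary.

Let $\rho$ be a defining function and put $t=-\log\rho$. The formulas for a conformal change give
\[
|\nabla t|=1+O(\rho),\qquad\nabla^2t=g_+-dt^2+O(\rho),
\]
where the constants may now depend on $X$. So along each ray from $o$, the function $y=\partial_rt$ satisfies
\[
\partial_ry=1-y^2+O(\rho).
\]
Fix a thin collar $\{\rho\le\rho_0\}\cong[0,\rho_0]\times M$ which does not contain $o$. Each ray first enters it at a bounded value of $r$, and $y\ge0$ at that moment. The equation shows that the ray then stays in the collar, and that $y\to1$ uniformly as $r\to\infty$. Thus the angle between the geodesic sphere of radius $r$ and the level sets of $\rho$ tends to zero uniformly.

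Since $\rho^2g_+$ extends continuously to the boundary, the collar projection restricts on a large geodesic sphere to a local diffeomorphism $\pi_r\colon S^n\to M$, and $K(\pi_r^*g,\gamma_r)\to1$. This map is a covering, and hence a diffeomorphism because $M$ is simply connected. For large $j$, the map $F=F_j\circ\pi_{r_j}^{-1}$ has the required property.
\end{proof}

\end{document}
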